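\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\bB}{\mathbb B}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
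\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\title[Rigidity of noncommutative Poisson boundaries]{Rigidity of noncommutative Poisson boundaries of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G$ be a lattice in a connected semisimple real Lie group $G$ with trivial center and no compact factors. We prove that the inclusion of the group factor $L\G$ in its noncommutative Poisson boundary $\G\ltimes L^\infty(G/P)$ determines the pair $(G,\G)$, and we describe all isomorphisms between two such inclusions. Using tightness, we deduce that an isomorphism between the group factors of two lattices comes from an isomorphism of the ambient Lie groups as soon as it preserves one specific bimodule, or has a normal completely positive extension to the boundaries.
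\end{abstract}

\maketitle

\section{Introduction}

The rigidity theorems of Mostow and Margulis are proved on the boundary, in two steps. An isomorphism between lattices is first turned into an equivariant map between Furstenberg boundaries, and this map is then shown to be algebraic. In its measurable form the second step does not depend on the rank. Even for Fuchsian groups, a boundary map that preserves the Lebesgue measure class is a M\"obius transformation (see \cite{Sul}).

Connes' rigidity conjecture for a higher rank lattice $\G<G$ predicts that the group factor $L\G$ remembers the ambient group $G$, and in its strong form $\G$ itself; see \cite{Hou}. The natural boundary in this setting is the inclusion
\[
L\G\subset \cB_\G:=\G\ltimes L^\infty(G/P),
\]
where $P$ is a minimal parabolic subgroup. This is the noncommutative Poisson boundary of $L\G$, in the sense of \cite{Izu,DP}, for Furstenberg's random walk on $\G$ \cite{Fur}. Since these boundaries are injective, every isomorphism $L\G\to L\La$ between two such factors extends to a unital completely positive (ucp) map $\cB_\G\to\cB_\La$. The second step, however, has been missing. Even an extension that is an isomorphism has no evident reason to respect the commutative subalgebras, so there is no map on points to which the classical arguments could be applied.

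Some information about $G$ is known to survive in the inclusion. For irreducible higher rank lattices, the noncommutative factor theorem of Boutonnet and Houdayer \cite{Hou,BH} lists the intermediate von Neumann algebras, and shows that the inclusion remembers the real rank of $G$. Houdayer and Ioana \cite{HI} recovered the Weyl group from the larger inclusion associated with the space of pairs of opposite flags. Invariant subalgebras of $\cB_\G$ are studied by Zhou \cite{Zhou}. In arbitrary rank, Hartman and Kalantar \cite{HK}, extending a result of Suzuki \cite{Suz}, used their notion of tightness to show that no proper intermediate algebra is injective. We are not aware of an earlier result that recovers $G$, or $\G$, from the inclusion.

Our main theorem supplies the second step. Throughout, $G$ and $H$ are non-trivial connected semisimple real Lie groups with trivial center and no compact factors, and $\G<G$ and $\La<H$ are lattices. They need not be cocompact or irreducible, and there is no restriction on the rank. We write $X$ and $Y$ for the Furstenberg boundaries of $G$ and $H$, and $u_g$ and $u'_s$ for the canonical unitaries of $L\G$ and $L\La$.

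\begin{thm*}[Theorem \ref{thm:main}]
Let $\Theta\colon\cB_\G\to\cB_\La$ be an isomorphism with $\Theta(L\G)=L\La$. Then there are a Lie group isomorphism $\delta\colon G\to H$ with $\delta(\G)=\La$, a character $\chi\colon\G\to\bT$ and a unitary $w\in L\La$ such that
\[
\Theta(fu_g)=\chi(g)\,w\,(f\circ\delta_*^{-1})\,u'_{\delta(g)}\,w^*\qquad(f\in L^\infty(X),\ g\in\G),
\]
where $\delta_*\colon X\to Y$ is the map induced by $\delta$.
\end{thm*}

Thus the inclusion is a complete invariant of the pair $(G,\G)$. For Fuchsian groups it sees the hyperbolic metric, which the abstract group does not (Example~\ref{ex:fuchsian}).

Tightness allows us to weaken the hypothesis considerably. The boundary turns out to be encoded in a single bimodule.

\begin{defn*}
The \emph{Koopman bimodule} $\cK_\G$ is the Hilbert $L\G$-$L\G$-bimodule $L^2(X)\otimes\ell^2(\G)$, on which $\G$ acts diagonally from the left, by the Koopman and regular representations, and by translation of $\ell^2(\G)$ from the right.
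\end{defn*}

\begin{thm*}[Theorem \ref{thm:equiv}]
For an isomorphism $\theta\colon L\G\to L\La$ the following are equivalent.
\begin{enumerate}
\item Up to a character and an inner automorphism, $\theta$ is induced by a Lie group isomorphism $G\to H$ that maps $\G$ onto $\La$.
\item $\theta$ extends to an isomorphism $\cB_\G\to\cB_\La$.
\item $\theta$ extends to a normal ucp map $\cB_\G\to\cB_\La$.
\item $\theta$ carries $\cK_\G$ to $\cK_\La$.
\end{enumerate}
\end{thm*}

As in Mostow's theory there is a dichotomy: either $\theta$ is algebraic, or every ucp extension of $\theta$ to the boundary is singular (Corollary~\ref{cor:dichotomy}). We do not prove Connes' conjecture. What we show is that its strong form is equivalent to the statement that the singular case does not occur in higher rank.

The idea of the proof is as follows. A commutative boundary can be multiplied with itself, and on $X\times X$ there is a second copy of $L^\infty(X)$ that commutes with the first. We show that this second copy can be read off from the inclusion. The modular group of $\cB_\G$ twists the Koopman representation into a line of principal series representations $\pi_t$. Two intertwiners between these are unique up to scalars, and hence canonical. As $t\to\infty$, conjugation by their product moves the first copy of $L^\infty(X)$ to the second. So an isomorphism of inclusions is compatible with all the powers $X^n$. For large $n$ the action of $\G$ on $X^n$ has a fundamental domain, and this domain produces the unitary $w$.

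The product of intertwiners that we use is modelled on the $R$-operators of Derkachov and Manashov \cite{DM}. The expectation that a connected manifold should have no genuinely quantum symmetry comes from the work of Goswami \cite{Gos}. No result of these two papers is needed.

\medskip

The rest of this section collects notation and standard facts. Objects attached to $(H,\La)$ carry a prime.

We regard $X=G/P$ as the set of minimal parabolic subgroups of $G$. For $\xi\in X$, let $\fp_\xi\subset\fg$ be the corresponding Lie algebra and $\fn_\xi$ its nilradical. Fix a maximal compact subgroup $K<G$ and let $\nu$ be the $K$-invariant probability measure on $X$. Put $(gf)(\xi)=f(g^{-1}\xi)$ and $k_g=d(g\nu)/d\nu$. The group $G$ acts faithfully and analytically on the connected manifold $X$, so the action of $\G$ is essentially free. This action is amenable, and $\G$ is ICC by the Borel density theorem; see \cite{Zim}. Hence $L\G$ is a $\mathrm{II}_1$ factor, with trace $\tau$, the algebra $\cB_\G$ is injective, and $L^\infty(X)$ is maximal abelian in $\cB_\G$.

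Let $E\colon\cB_\G\to L^\infty(X)$ be the canonical conditional expectation and $\varphi=\nu\circ E$. We write $\sigma_t=\sigma^\varphi_{-t}$ for the modular group of $\varphi$ with time reversed, so that
\[
\sigma_t(f)=f,\qquad \sigma_t(u_g)=k_g^{it}u_g .
\]
By Connes' cocycle theorem, $\sigma_t$ is independent of the state $\varphi$ up to inner automorphisms. For this and for standard forms see \cite{Tak}.

\subsection*{Boundary representations}
For $t\in\bR$ define a unitary representation of $G$ on $L^2(X)=L^2(X,\nu)$ by
\[
\pi_t(g)\phi=k_g^{1/2+it}\,(g\phi).
\]
The Koopman representation is $\pi_0$. The $\pi_t$ are spherical unitary principal series representations whose parameters are multiples of $\rho$, the half-sum of the positive restricted roots. We use the following facts.

\begin{itemize}
\item[(R1)] Each $\pi_t$ is irreducible \cite{Kos}. Since $-\rho$ is a Weyl conjugate of $\rho$, there is a unitary $I_t$ on $L^2(X)$ with $I_t\pi_t(g)=\pi_{-t}(g)I_t$ for all $g\in G$ \cite{Kna}.
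\item[(R2)] The coefficients of $\pi_t$ at continuous functions lie in $L^{2+\varepsilon}(G)$ for every $\varepsilon>0$, but $\pi_t$ is not contained in the regular representation of $G$ \cite{Kna}.
\item[(R3)] If $G$ is simple, then the $K$-finite coefficients of every non-trivial irreducible unitary representation lie in $L^q(G)$ for some $q<\infty$ \cite{Cow}.
\end{itemize}

Let $d=\dim X$. The Killing form induces a $G$-invariant symmetric bilinear form $\langle\cdot,\cdot\rangle$ on $\bigwedge^d\fg$, and the Cartan involution gives a $K$-invariant Euclidean norm on this space. Let $v_\xi$ be a unit vector in the line $\bigwedge^d\fn_\xi$. Then $k_g(\xi)=\|g^{-1}v_\xi\|^{-1}$. Therefore the kernel $\kappa(\xi,\eta)=|\langle v_\xi,v_\eta\rangle|$ satisfies
\begin{equation}\label{eq:kappa}
\kappa(g^{-1}\xi,g^{-1}\eta)=k_g(\xi)\,k_g(\eta)\,\kappa(\xi,\eta).
\end{equation}
It is smooth and positive on the set of opposite pairs. This set is a conull open orbit $G/Z_G(A)$, where $A$ is a maximal split torus. By \eqref{eq:kappa}, the measure $\kappa^{-1}\,\nu\otimes\nu$ is $G$-invariant.

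Finally, we put
\[
\cF=\bB(L^2(X))\vt L\G\ \subset\ \cE=\bB(L^2(X))\vt\cB_\G ,
\]
and we let $\iota\colon\cB_\G\to\cF$ be the normal embedding given by
\[
\iota(f)=f\otimes1,\qquad \iota(u_g)=\pi_0(g)\otimes u_g .
\]
This is the standard representation of $\cB_\G$, and the right action of $L\G$ in the standard form is the one on the factor $\ell^2(\G)$. In other words, $L^2(\cB_\G)=\cK_\G$ as $L\G$-$L\G$-bimodules, and $\cF$ is the commutant of the right action of $L\G$. Note that $\iota(\sigma_t(u_g))=\pi_t(g)\otimes u_g$.

\section{Tight inclusions and the Koopman bimodule}

Following \cite{HK}, an inclusion of $\G$-algebras is \emph{$\G$-tight} if the inclusion map is the only equivariant ucp map from the smaller algebra to the larger one. We let $\G$ act on $\cF$ by conjugation with the unitaries $\iota(u_g)$.

For representations of free groups, the uniqueness proved in the first two steps below is the \emph{monotony} of Kuhn and Steger \cite{KS}; see \cite{BG} for hyperbolic groups. Our first step is the case of equality in Herz's majorization principle \cite{Her}. The other two steps are the arguments of \cite[Theorem 2.11 and Lemma 2.12]{HK}.

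\begin{thm}\label{thm:tight}
The inclusion $C(X)\otimes1\subset\cF$ is $\G$-tight.
\end{thm}

\begin{proof}
First let $\Psi\colon C(X)\to\bB(L^2(X))$ be a ucp map that is equivariant under all of $G$. Let $\Psi=S^*Q(\cdot)S$ be its minimal Stinespring dilation. The dilation space carries a unitary representation $\tilde\pi$ of $G$ which is covariant with $Q$ and satisfies $\tilde\pi(g)S=S\pi_0(g)$. Put $v=S1$. The state $f\mapsto\langle Q(f)v,v\rangle$ is $K$-invariant, so it equals $\nu$. Hence each of the vectors
\[
Q(k_g^{-1/4})\tilde\pi(g)v\qquad\text{and}\qquad Q(k_g^{1/4})v
\]
has squared norm $\int k_g^{1/2}\,d\nu$. Their inner product is $\langle\pi_0(g)1,1\rangle$, which is the same number. So they are equal, that is, $\tilde\pi(g)v=Q(k_g^{1/2})v$. It follows that
\[
\langle\Psi(f)\pi_0(g)1,\pi_0(h)1\rangle=\int fk_g^{1/2}k_h^{1/2}\,d\nu=\langle f\pi_0(g)1,\pi_0(h)1\rangle
\]
for all $g,h\in G$. The vector $1$ is cyclic by (R1), so $\Psi(f)=f$.

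Next suppose that $\Psi\colon C(X)\to\bB(L^2(X))$ is only $\G$-equivariant. The ucp maps $\Psi_g(f)=\pi_0(g)\Psi(g^{-1}f)\pi_0(g)^*$ depend only on $g\G$. Their average over $G/\G$ is $G$-equivariant, so it is the inclusion map. By the Schwarz inequality,
\[
\int_{G/\G}|\Psi_g(f)-f|^2\,dg\le\int_{G/\G}\Psi_g(|f|^2)\,dg-|f|^2=0 .
\]
The integrand is strongly continuous in $g$, so $\Psi(f)=f$.

Finally, let $\Psi\colon C(X)\to\cF$ be a $\G$-equivariant ucp map. The conditional expectation $\id\otimes\tau$ is equivariant, so $(\id\otimes\tau)\Psi(f)=f$ for all $f$. By the Schwarz inequality again, $(\id\otimes\tau)(|\Psi(f)-f\otimes1|^2)=0$. Since $\id\otimes\tau$ is faithful, $\Psi(f)=f\otimes1$.
\end{proof}

In \cite[Corollary 4.13]{HK}, tightness is used to show that the crossed product is a minimal injective extension of $L\G$. Inside $\cF$ we obtain a least one.

\begin{cor}\label{cor:least}
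Every injective von Neumann algebra $N$ with $\iota(L\G)\subset N\subset\cF$ contains $\iota(\cB_\G)$.
\end{cor}

\begin{proof}
A conditional expectation of $\cF$ onto $N$ is $\iota(L\G)$-bimodular, and therefore $\G$-equivariant. By Theorem~\ref{thm:tight} it fixes $C(X)\otimes1$ pointwise. So $N$ contains a generating set of $\iota(\cB_\G)$.
\end{proof}

\subsection{Irreducibility}
We need two relative commutants to be trivial. The next lemma is a version with coefficients of a theorem of Cowling and Steger \cite{CS}, and we follow their method.

\begin{lem}\label{lem:CS}
Let $c$ be a unitary representation of $\G$ on a separable Hilbert space, and let $t\in\bR$. Every bounded $\G$-intertwiner $T$ from $\pi_t$ to $\pi_t\otimes c$ has the form $\phi\mapsto\phi\otimes v$ with $v$ a $\G$-invariant vector.
\end{lem}

\begin{proof}
We first show that $\pi_t$ is not contained in $\pi_t\otimes\varrho$ when $\varrho$ is a separable unitary representation of $G$ without non-zero invariant vectors. Such a $\varrho$ is a finite direct sum of representations, each of which has no invariant vectors for some simple factor of $G$. The restriction of $\pi_t$ to a simple factor is a multiple of the corresponding representation of that factor. So we may assume that $G$ is simple.

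Write $\varrho=\int^\oplus\varrho_z\,dz$ with $\varrho_z$ irreducible and non-trivial, and suppose that $S$ is an isometric intertwiner from $\pi_t$ to $\pi_t\otimes\varrho$. For every Borel set $B$ of parameters, $S^*(1\otimes1_B)S$ is a scalar. Hence there is a density $h$ such that, for each $\phi$, we have $\|(S\phi)_z\|^2=h(z)\|\phi\|^2$ almost everywhere. Using countable dense sets of vectors and group elements, we get $\pi_t\subset\pi_t\otimes\varrho_z$ for some $z$. By (R2), (R3) and H\"older's inequality, $\pi_t\otimes\varrho_z$ has a dense set of vectors with square integrable coefficients. It is therefore contained in a multiple of the regular representation. This contradicts (R2).

Now define
\[
(\tilde T\phi)(g)=(\pi_t(g)\otimes1)\,T\,\pi_t(g)^{-1}\phi\qquad(g\in G).
\]
Since $G/\G$ has finite volume, $\tilde T$ is a bounded $G$-intertwiner from $\pi_t$ to $\pi_t\otimes\operatorname{Ind}_\G^Gc$. The invariant vectors of $\operatorname{Ind}_\G^Gc$ are the constant functions whose value is $\G$-invariant. By the first part, each of the continuous functions $\tilde T\phi$ is constant, with value in the tensor product of $L^2(X)$ and the space of invariant vectors of $c$. So $T$ is a $G$-intertwiner from $\pi_t$ to a multiple of $\pi_t$, and Schur's lemma applies.
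\end{proof}

\begin{prop}\label{prop:comm}
The following hold.
\begin{enumerate}
\item $\iota(\sigma_t(L\G))'\cap\cF=\bC$ for every $t\in\bR$. In particular, $(L\G)'\cap\cB_\G=\bC$.
\item $\iota(\cB_\G)'\cap\cE=\bC$. In particular, $\G$ acts ergodically on $X\times X$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $c$ be the conjugation representation of $\G$ on $\ell^2(\G)$. Since $\G$ is ICC, its invariant vectors are the multiples of $\delta_e$.

(1) If $T\in\cF$ commutes with all $\pi_t(g)\otimes u_g$, then $\phi\mapsto T(\phi\otimes\delta_e)$ intertwines $\pi_t$ with $\pi_t\otimes c$. This map determines $T$, so $T$ is a scalar by Lemma~\ref{lem:CS}.

(2) An element $T$ of the relative commutant commutes with $L^\infty(X)\otimes1$, so it lies in $L^\infty(X)\vt\cB_\G$. Let $T_h\in L^\infty(X\times X)$, $h\in\G$, be its Fourier coefficients. Then $\sum_h|T_h|^2\le\|T\|^2$, and commutation with $\iota(u_g)$ gives $T_{ghg^{-1}}=gT_h$. So $(T_h)_h$ is a bounded measurable map $G/Z_G(A)\to\ell^2(\G)$ which is equivariant for $c$. It defines an $A$-invariant vector in $\operatorname{Ind}_\G^Gc$. By Mautner's lemma, this vector is invariant under two opposite maximal unipotent subgroups, and these generate $G$. Hence the map is constant, with value in $\bC\delta_e$.
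\end{proof}

\section{High frequency limits: the second boundary action}

Besides $\iota$, there is a second natural embedding of $\cB_\G$ in $\cE$ which agrees with $\iota$ on $L\G$.

\begin{defn}
The \emph{second boundary action} is the normal $*$-homomorphism $\beta\colon\cB_\G\to\cE$ given by
\[
\beta(f)=1\otimes f,\qquad\beta(u_g)=\pi_0(g)\otimes u_g .
\]
\end{defn}

It exists because $(\id\otimes\iota)\circ\beta$ is obtained from $(\id\otimes\iota)\circ\iota$ by exchanging the two copies of $L^2(X)$. The definition refers to the subalgebra $L^\infty(X)$. The aim of this section is to show that $\beta$ nevertheless depends only on the inclusion $L\G\subset\cB_\G$.

Write $\hat\sigma_t=\id\otimes\sigma_t\in\Aut(\cE)$, and consider the unitaries
\[
a_t=I_t\otimes1\in\cF,\qquad W_t=\kappa^{-it}\in L^\infty(X)\vt L^\infty(X)\subset\cE .
\]
By (R1) and \eqref{eq:kappa} they satisfy
\begin{align}
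a_t\,\iota(\sigma_t(m))\,a_t^*&=\iota(\sigma_{-t}(m))&&(m\in L\G),\label{eq:a}\\
W_t\,\iota(x)\,W_t^*&=\hat\sigma_t\big(\iota(\sigma_t(x))\big)&&(x\in\cB_\G).\label{eq:W}
\end{align}
For \eqref{eq:W}, both sides send $f$ to $f\otimes1$ and $u_g$ to $\pi_t(g)\otimes k_g^{it}u_g$. By Proposition~\ref{prop:comm}, these equations determine the unitaries $a_t\in\cF$ and $W_t\in\cE$ up to scalars. Define normal $*$-homomorphisms $\beta_t\colon\cB_\G\to\cE$ by
\begin{equation}\label{eq:betat}
\beta_t(x)=W_t^*\;\hat\sigma_t\big(a_t^*\,\iota(\sigma_{-t}(x))\,a_t\big)\;W_t .
\end{equation}
Then $\beta_t=\iota=\beta$ on $L\G$. For $f\in L^\infty(X)$, the element $\beta_t(f)$ lies in $\bB(L^2(X))\vt L^\infty(X)$ and is the field of operators
\begin{equation}\label{eq:field}
\eta\ \longmapsto\ \kappa(\cdot,\eta)^{it}\;I_t^*\,f\,I_t\;\kappa(\cdot,\eta)^{-it}.
\end{equation}

The next lemma says that $I_t$ focuses a wave with phase $\kappa(\cdot,\eta)^{-it}$ at the point $\eta$. The proof uses defect measures, as in \cite{Ger}, and needs no formula for $I_t$.

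\begin{lem}\label{lem:focus}
Fix $\eta\in X$, and let $\phi$ be a smooth function with compact support in the set of points opposite to $\eta$. Put $\psi_t=I_t\big(\kappa(\cdot,\eta)^{-it}\phi\big)$. Then $|\psi_t|^2\nu\to\|\phi\|_2^2\,\delta_\eta$ in the weak* topology as $t\to\infty$.
\end{lem}

\begin{proof}
For $Z\in\fg$, let $\tilde Z$ be the corresponding vector field on $X$, and let $b_Z$ be the derivative of $s\mapsto k_{\exp sZ}$ at $s=0$. On smooth functions,
\[
d\pi_t(Z)=-\tilde Z+(\tfrac12+it)\,b_Z .
\]
If $Z\in\fp_\xi$, then $\tilde Z(\xi)=0$ and $b_Z(\xi)=\operatorname{tr}(\operatorname{ad}Z|_{\fn_\xi})$.

The function $e_t=\kappa(\cdot,\eta)^{-it}\phi$ is smooth, and hence so is $\psi_t$, being a smooth vector of $\pi_{-t}$. For every $Z\in\fg$ we have
\[
\|d\pi_{-t}(Z)\psi_t\|_2=\|d\pi_t(Z)e_t\|_2=O(t).
\]
The fields $\tilde Z$ span every tangent space. So $\|\nabla\psi_t\|_2=O(t)$ for any fixed Riemannian metric on $X$.

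If $p\in G$ fixes $\eta$, then \eqref{eq:kappa} gives
\[
\pi_t(p)e_t=k_p(\eta)^{-it}\,\kappa(\cdot,\eta)^{-it}\,\pi_0(p)\phi .
\]
Differentiating, we get $d\pi_t(Z)e_t=-it\,b_Z(\eta)e_t+O(1)$ in $L^2(X)$ for $Z\in\fp_\eta$. Applying $I_t$ and dividing by $t$, we obtain
\begin{equation}\label{eq:micro}
t^{-1}\tilde Z\psi_t=-i\big(b_Z-b_Z(\eta)\big)\psi_t+O(t^{-1})\qquad(Z\in\fp_\eta).
\end{equation}

Take any sequence $t\to\infty$ along which $|\psi_t|^2\nu$ and $|t^{-1}\nabla\psi_t|^2\nu$ converge, say to the finite measures $m$ and $m_1$. By \eqref{eq:micro},
\[
|b_Z-b_Z(\eta)|^2\,m\le|\tilde Z|^2\,m_1\qquad(Z\in\fp_\eta).
\]
Let $h$ be the density of the absolutely continuous part of $m_1$ with respect to $m$. For $m$-almost every $\zeta$ we have $h(\zeta)<\infty$ and
\[
|b_Z(\zeta)-b_Z(\eta)|^2\le h(\zeta)\,|\tilde Z(\zeta)|^2 ,
\]
first for $Z$ in a countable dense subset of $\fp_\eta$, and then for all $Z\in\fp_\eta$. In particular, $b_Z(\zeta)=b_Z(\eta)$ for all $Z\in\fp_\zeta\cap\fp_\eta$.

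By the Bruhat decomposition, $\fp_\zeta\cap\fp_\eta$ contains the Lie algebra of a maximal split torus. On this Lie algebra, $Z\mapsto b_Z(\zeta)$ and $Z\mapsto b_Z(\eta)$ are the sums, with multiplicities, of the positive roots for $\zeta$ and for $\eta$. Such a sum lies in the interior of its Weyl chamber, so $\zeta=\eta$. Thus $m$ is concentrated at $\eta$, and its mass is $\|\phi\|_2^2$.
\end{proof}

\begin{thm}\label{thm:limit}
For every $x\in\cB_\G$, we have $\beta_t(x)\to\beta(x)$ strongly as $t\to\infty$.
\end{thm}

\begin{proof}
Let $f\in C(X)$ and $\eta\in X$. For $\phi$ as in Lemma~\ref{lem:focus}, formula \eqref{eq:field} gives
\[
\big\|\big(\beta_t(f)(\eta)-f(\eta)\big)\phi\big\|_2=\|(f-f(\eta))\psi_t\|_2\to0 .
\]
Such $\phi$ are dense in $L^2(X)$. By bounded convergence in $\eta$, we get $\beta_t(f)\to1\otimes f$ strongly. So the theorem holds on the $*$-algebra $\cB_0$ generated by $C(X)$ and the unitaries $u_g$.

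Choose a faithful normal $K$-invariant state $\omega$ on $\bB(L^2(X))$, and put $\Omega=\omega\otimes\varphi$. We claim that $\Omega\circ\beta_t=\varphi=\Omega\circ\beta$. Indeed, for $g\ne e$ the map $\id\otimes E$ vanishes on $\beta_t(fu_g)=\beta_t(f)(\pi_0(g)\otimes u_g)$. The restriction of $\Omega\circ\beta_t$ to $L^\infty(X)$ is $K$-invariant, because $\kappa$ is $K$-invariant and $I_t$ commutes with $\pi_0(K)$. So this restriction is $\nu$, and the claim for $\beta_t$ follows by normality. The claim for $\beta$ is clear.

Write $\|a\|_\Omega=\Omega(a^*a)^{1/2}$, and similarly for $\varphi$. For $x\in\cB_\G$ and $x_0\in\cB_0$ we now have
\[
\|\beta_t(x)-\beta(x)\|_\Omega\le\|\beta_t(x_0)-\beta(x_0)\|_\Omega+2\|x-x_0\|_\varphi .
\]
The algebra $\cB_0$ is $\|\cdot\|_\varphi$-dense in $\cB_\G$, and $\|\cdot\|_\Omega$ induces the strong topology on bounded sets. This proves the theorem.
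\end{proof}

For the rest of this section and the next, we fix an isomorphism $\Theta\colon\cB_\G\to\cB_\La$ with $\Theta(L\G)=L\La$, and use it to identify
\[
M=L\G=L\La,\qquad\cB=\cB_\G=\cB_\La,\qquad L^2(M)=\ell^2(\G)=\ell^2(\La).
\]
By uniqueness of the standard form there is a unitary
\[
U\colon L^2(X)\otimes L^2(M)\to L^2(Y)\otimes L^2(M)
\]
which intertwines the left and the right actions of $\cB$. It commutes with the right action of $M$, so $U\in\bB(L^2(X),L^2(Y))\vt M$. Thus $\Ad U$ maps $\cF$ onto $\cF'$ and $\cE$ onto $\cE'$, and $\iota'=\Ad U\circ\iota$. (Here $\cF'$ and $\cE'$ are the algebras attached to $\La$, not commutants.)

\begin{thm}\label{thm:canonical}
We have $\beta'=\Ad U\circ\beta$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:limit}, applied to both lattices, it suffices to show that $\beta'_t=\Ad U\circ\beta_t$ for each $t$. Fix $t$. By Connes' cocycle theorem there are unitaries $w_\pm\in\cB$ with $\sigma'_{\pm t}=\Ad w_\pm\circ\sigma_{\pm t}$. Put $U_\pm=U\iota(w_\pm)$, so that
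\[
\iota'\circ\sigma'_{\pm t}=\Ad U_\pm\circ\iota\circ\sigma_{\pm t}.
\]
The unitary $U_-a_tU_+^*$ lies in $\cF'$ and satisfies equation \eqref{eq:a} for $\La$. So it is a scalar multiple of $a'_t$, and
\begin{equation}\label{eq:transport}
a_t'^*\,\iota'(\sigma'_{-t}(x))\,a'_t=U_+\,a_t^*\,\iota(\sigma_{-t}(x))\,a_t\,U_+^*\qquad(x\in\cB).
\end{equation}
Let $R=(\id\otimes\sigma'_t)(U_+)\,(1\otimes w_+)$, a unitary in $\bB(L^2(X),L^2(Y))\vt\cB$. Then
\begin{equation}\label{eq:R}
\hat\sigma'_t(U_+TU_+^*)=R\,\hat\sigma_t(T)\,R^*\qquad(T\in\cE).
\end{equation}
Taking $T=\iota(\sigma_t(x))$ and using \eqref{eq:W}, we find
\[
\hat\sigma'_t\big(\iota'(\sigma'_t(x))\big)=RW_tU^*\,\iota'(x)\,UW_t^*R^* .
\]
So the unitary $RW_tU^*\in\cE'$ satisfies equation \eqref{eq:W} for $\La$, and it is a scalar multiple of $W'_t$. Substituting this, \eqref{eq:transport} and \eqref{eq:R} in the definition \eqref{eq:betat} of $\beta_t'$ gives
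\[
\beta'_t(x)=UW_t^*\;\hat\sigma_t\big(a_t^*\,\iota(\sigma_{-t}(x))\,a_t\big)\;W_tU^*=U\beta_t(x)U^* .\qedhere
\]
\end{proof}

\section{Isomorphisms of boundary inclusions}

We now recover the lattice from the second boundary action. We begin with the linear algebra of the Furstenberg boundary. Put $p_\xi=v_\xi\otimes v_\xi$, and let $V$ be the real linear span of the vectors $p_\xi$, $\xi\in X$. It carries an action of $G$ with $gp_\xi\in\bR_{>0}\,p_{g\xi}$, and an invariant symmetric bilinear form with $\langle p_\xi,p_\eta\rangle=\kappa(\xi,\eta)^2$. Recall that a \emph{projective frame} is a tuple of $\dim V+1$ lines in $V$, any $\dim V$ of which span $V$.

\begin{lem}\label{lem:frames}
Let $n=\dim V+1$.
\begin{enumerate}
\item The form on $V$ is non-degenerate, and $G$ embeds in $\PGL(V)$ as the identity component of a real algebraic subgroup.
\item For almost every $(\xi_1,\dots,\xi_n)\in X^n$, the lines $\bR p_{\xi_i}$ form a projective frame.
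\item There is a Borel set $F\subset X^n$ whose $\G$-translates partition a conull set.
\end{enumerate}
\end{lem}

\begin{proof}
The Cartan involution $\vartheta$ permutes the vectors $p_\xi$, so it preserves $V$, and $\langle a,\vartheta a\rangle>0$ for non-zero $a\in V$. Hence the form is non-degenerate. The map $\xi\mapsto\bR p_\xi$ is injective and equivariant, so $G\to\PGL(V)$ is injective. The image of a connected semisimple group in a linear algebraic group is the identity component of a real algebraic subgroup. This gives (1).

The determinant of $p_{\xi_1},\dots,p_{\xi_{n-1}}$ is a non-zero analytic function on the connected manifold $X^{n-1}$. This gives (2). Finally, $\PGL(V)$ acts simply transitively on projective frames and contains $\G$ as a discrete subgroup. So $\G$ has a Borel fundamental domain in the space of frames, and we take $F$ to be its preimage.
\end{proof}

Let $J\colon\cB\to L^\infty(Y)\vt\bB(\ell^2(\La))$ be the regular covariant representation associated with $\La$:
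\[
J(m)=1\otimes m\quad(m\in M),\qquad J(f')(y)=\sum_{s\in\La}f'(sy)\,e_s\quad(f'\in L^\infty(Y)),
\]
where $e_s$ is the projection onto $\bC\delta_s$. Its range commutes with the unitaries $\pi'_0(s)\otimes r_s$, where $r$ is the right regular representation of $\La$. We are going to apply $J$ to the \emph{other} commutative algebra, $L^\infty(X)$.

\begin{lem}\label{lem:legs}
For every $n$ there is a normal unital $*$-homomorphism
\[
J_n\colon L^\infty(X^n)\to L^\infty(Y^n)\vt\bB(\ell^2(\La))
\]
such that
\[
J_n(f_1\otimes\dots\otimes f_n)(y_1,\dots,y_n)=J(f_1)(y_1)\cdots J(f_n)(y_n).
\]
\end{lem}

\begin{proof}
For $1\le j\le n$, let $\varrho^n_j$ be the normal representation of $\cB$ on $L^2(Y^n)\otimes\ell^2(\La)$ in which $f'\in L^\infty(Y)$ acts as multiplication by $f'(y_j)$, and $u'_s$ acts as $\pi'_0(s)^{\otimes n}\otimes u'_s$. For fixed $n$ these representations agree on $M$. Moreover,
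\[
\varrho^{n+1}_1=(\id\otimes\varrho^n_1)\circ\iota',\qquad\varrho^{n+1}_{j+1}=(\id\otimes\varrho^n_j)\circ\beta' .
\]
The second leg of $U$ lies in $M$, so the unitary $\tilde U=(\id\otimes\varrho^n_j)(U)$ does not depend on $j$. By Theorem~\ref{thm:canonical}, for $f\in L^\infty(X)$,
\[
\tilde U^*\varrho^{n+1}_1(f)\,\tilde U=f\otimes1,\qquad\tilde U^*\varrho^{n+1}_{j+1}(f)\,\tilde U=1\otimes\varrho^n_j(f).
\]
By induction on $n$, the map $f_1\otimes\dots\otimes f_n\mapsto\varrho^n_1(f_1)\cdots\varrho^n_n(f_n)$ extends to a normal unital $*$-homomorphism on $L^\infty(X^n)$.

Now conjugate by the unitary $\sum_s\pi'_0(s^{-1})^{\otimes n}\otimes e_s$. This turns $\varrho^n_j(x)$ into the field $(y_1,\dots,y_n)\mapsto J(x)(y_j)$. It suffices to check this for $x=f'$ and $x=u'_s$, where it is immediate.
\end{proof}

\begin{prop}\label{prop:grouplike}
There are a group isomorphism $\delta\colon\G\to\La$, a character $\chi$ of $\G$ and a unitary $w\in M$ such that
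\[
u_g=\chi(g)\,w\,u'_{\delta(g)}\,w^*\quad(g\in\G)\qquad\text{and}\qquad w^*L^\infty(X)\,w=L^\infty(Y).
\]
\end{prop}

\begin{proof}
Let $\cD\subset\bB(L^2(M))$ be the von Neumann algebra generated by the slices $(\omega\otimes\id)(J(f))$, where $\omega\in L^1(Y)$ and $f\in L^\infty(X)$. Then $J(L^\infty(X))\subset L^\infty(Y)\vt\cD$, and so $J_n$ takes values in $L^\infty(Y^n)\vt\cD$. By Lemma~\ref{lem:legs} with $n=2$, the operators $J(f_1)(y_1)$ and $J(f_2)(y_2)$ commute for almost all $(y_1,y_2)$. Hence $\cD$ is abelian.

Since $J(gf)=(1\otimes u_g)J(f)(1\otimes u_g)^*$, the unitaries $u_g$ normalize $\cD$, and each $J_n$ is $\G$-equivariant. Since $J(f)$ commutes with $\pi'_0(s)\otimes r_s$, the unitaries $r_s$ normalize $\cD$ as well.

Take $n$ and $F$ as in Lemma~\ref{lem:frames}. The projections $(1\otimes u_g)J_n(1_F)(1\otimes u_g)^*$ sum to $1$. Evaluating at a generic point of $Y^n$, we get a projection $q\in\cD$ with
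\[
\sum_{g\in\G}u_g\,q\,u_g^*=1 .
\]
The vectors $u_g^*\hat1$ form an orthonormal basis of $L^2(M)$. Therefore
\[
\operatorname{Tr}(q)=\sum_{g\in\G}\langle q\,u_g^*\hat1,u_g^*\hat1\rangle=1 ,
\]
and $q$ is the projection onto a unit vector whose $\G$-translates form an orthonormal basis. Such a vector is a trace vector for $M$, so it equals $\hat w$ for a unitary $w\in M$. The projections onto the lines $\bC\,u_g\hat w$ generate a maximal abelian subalgebra of $\bB(L^2(M))$, which must therefore be $\cD$.

The unitaries $r_s$ permute the minimal projections of $\cD$. So each $wu'_s$ is a scalar multiple of some $u_gw$. Both families are orthonormal bases of $L^2(M)$, so this defines a bijection between $\La$ and $\G$. We obtain $u_g=\chi(g)wu'_{\delta(g)}w^*$ with $\delta$ bijective, and multiplying two such identities shows that $\delta$ and $\chi$ are homomorphisms.

It also follows that $\cD=w\,\ell^\infty(\La)\,w^*$. Hence $J(w^*L^\infty(X)w)$ is contained in $L^\infty(Y)\vt\ell^\infty(\La)$, and so it commutes with $J(L^\infty(Y))$. The algebras $w^*L^\infty(X)w$ and $L^\infty(Y)$ are maximal abelian in $\cB$ and commute, so they are equal.
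\end{proof}

We have now reached the commutative setting. The remaining step is the classical cross-ratio argument (cf.\ \cite{Sul}), which we include in the generality that we need.

\begin{lem}\label{lem:mostow}
Let $\delta\colon\G\to\La$ be an isomorphism, and let $\alpha\colon X\to Y$ be a measure class preserving Borel isomorphism with $\alpha(g\xi)=\delta(g)\alpha(\xi)$ almost everywhere. Then $\delta$ extends to a Lie group isomorphism $G\to H$, and $\alpha=\delta_*$ almost everywhere.
\end{lem}

\begin{proof}
The pullback of $\kappa'^{-1}\,\nu'\otimes\nu'$ under $\alpha\times\alpha$ is a $\G$-invariant measure equivalent to $\kappa^{-1}\,\nu\otimes\nu$. By ergodicity (Proposition~\ref{prop:comm}) the two are proportional. So there is a positive measurable function $h$ on $X$ such that the vectors $q_\xi=h(\xi)\,p'_{\alpha(\xi)}$ satisfy
\[
\langle p_\xi,p_\eta\rangle=\langle q_\xi,q_\eta\rangle\qquad\text{for almost all }(\xi,\eta).
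\]
By Fubini's theorem we can choose $\eta_1,\dots,\eta_N$ such that the $p_{\eta_i}$ span $V$, the $q_{\eta_i}$ span $V'$, and the identity holds at $(\xi,\eta_i)$ for almost every $\xi$. Pairing with these vectors defines linear maps $S\colon V\to\bR^N$ and $S'\colon V'\to\bR^N$, which are injective by Lemma~\ref{lem:frames}(1). Since $Sp_\xi=S'q_\xi$ almost everywhere, they have the same range. Hence $T=S'^{-1}S$ is a linear isomorphism with $Tp_\xi=q_\xi$ almost everywhere.

For $g\in\G$, the operator $T^{-1}\delta(g)^{-1}Tg$ fixes almost every line $\bR p_\xi$. It thus fixes a projective frame, and so it is a scalar. Therefore conjugation by $T$ carries $\G<\PGL(V)$ onto $\La<\PGL(V')$ and induces $\delta$. By the Borel density theorem, $G$ and $H$ are the identity components of the real Zariski closures of these two groups. So conjugation by $T$ is an isomorphism $G\to H$ extending $\delta$. For almost every $\xi$ it maps the stabilizer of $\bR p_\xi$ onto that of $\bR p'_{\alpha(\xi)}$, which means that $\alpha=\delta_*$.
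\end{proof}

\begin{thm}\label{thm:main}
Let $\Theta\colon\cB_\G\to\cB_\La$ be an isomorphism with $\Theta(L\G)=L\La$. Then there are a Lie group isomorphism $\delta\colon G\to H$ with $\delta(\G)=\La$, a character $\chi\colon\G\to\bT$ and a unitary $w\in L\La$ such that
\[
\Theta(fu_g)=\chi(g)\,w\,(f\circ\delta_*^{-1})\,u'_{\delta(g)}\,w^*\qquad(f\in L^\infty(X),\ g\in\G).
\]
Conversely, every such triple $(\delta,\chi,w)$ defines an isomorphism of the inclusions.
\end{thm}

\begin{proof}
Take $\delta$, $\chi$ and $w$ from Proposition~\ref{prop:grouplike}. The map $f\mapsto w^*\Theta(f)w$ is a $\delta$-equivariant isomorphism $L^\infty(X)\to L^\infty(Y)$. It is therefore of the form $f\mapsto f\circ\alpha^{-1}$ with $\alpha$ as in Lemma~\ref{lem:mostow}, and that lemma gives the formula.

For the converse, $\delta_*$ is a diffeomorphism which conjugates the two actions, so it induces an isomorphism of the crossed products. Compose it with the dual action of $\chi$ and with $\Ad w$.
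\end{proof}

\section{Applications: isomorphisms of group factors}

We say that an isomorphism $\theta\colon L\G\to L\La$ is \emph{algebraic} if there are $\delta$, $\chi$ and $w$ as in Theorem~\ref{thm:main} with $\theta(u_g)=\chi(g)wu'_{\delta(g)}w^*$ for all $g\in\G$. We say that $\theta$ \emph{carries $\cK_\G$ to $\cK_\La$} if there is a unitary $U\colon\cK_\G\to\cK_\La$ with $U(a\phi b)=\theta(a)U(\phi)\theta(b)$ for all $a,b\in L\G$ and $\phi\in\cK_\G$.

\begin{thm}\label{thm:equiv}
For an isomorphism $\theta\colon L\G\to L\La$ the following are equivalent.
\begin{enumerate}
\item $\theta$ is algebraic.
\item $\theta$ extends to an isomorphism $\cB_\G\to\cB_\La$.
\item $\theta$ extends to a normal ucp map $\cB_\G\to\cB_\La$.
\item $\theta$ carries $\cK_\G$ to $\cK_\La$.
\end{enumerate}
In this case the normal ucp extension is unique.
\end{thm}

\begin{proof}
We identify $M=L\G=L\La$ by means of $\theta$. The equivalence of (1) and (2) is Theorem~\ref{thm:main}. Clearly (2) implies (3), and (2) implies (4) by uniqueness of the standard form.

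$(4)\Rightarrow(2)$: The unitary $U$ intertwines the right actions of $M$, so $\Ad U$ maps $\cF$ onto the corresponding algebra for $\La$. It also maps $\iota(m)$ to $\iota'(m)$ for $m\in M$. By Corollary~\ref{cor:least}, $\iota(\cB_\G)$ is the least injective von Neumann algebra between $\iota(M)$ and $\cF$, and the same holds for $\La$. Hence $U\iota(\cB_\G)U^*=\iota'(\cB_\La)$, and $\iota'^{-1}\circ\Ad U\circ\iota$ is the required extension.

$(3)\Rightarrow(2)$: Let $\Phi\colon\cB_\G\to\cB_\La$ be a normal ucp map which is the identity on $M$. By injectivity there is a ucp map $\Psi\colon\cB_\La\to\cB_\G$ which is the identity on $M$. Both maps are $M$-bimodular, so Theorem~\ref{thm:tight} for $\La$ shows that $\Phi\Psi$ is the identity on $C(Y)$. For $f\in C(Y)$ and $x=\Psi(f)$,
\[
|f|^2=\Phi(x)^*\Phi(x)\le\Phi(x^*x)\le\Phi\Psi(|f|^2)=|f|^2 ,
\]
and similarly for $x^*$. So the multiplicative domain $N$ of $\Phi$ contains $M$ and $\Psi(C(Y))$. Since $\Phi$ is normal, $N$ is a von Neumann algebra and $\Phi|_N$ is a normal $*$-homomorphism onto $\cB_\La$. Its kernel is generated by a central projection of $N$, which is a scalar by Proposition~\ref{prop:comm}(1). Thus $N\cong\cB_\La$ is injective, and $N=\cB_\G$ by Corollary~\ref{cor:least}. So $\Phi$ itself is an isomorphism.

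Finally, if $\Phi_1$ and $\Phi_2$ are normal ucp extensions, then both are isomorphisms, and $\Phi_1^{-1}\Phi_2$ fixes $M$ pointwise. It fixes $C(X)$ by tightness, so it is the identity.
\end{proof}

\begin{cor}\label{cor:dichotomy}
Every isomorphism $\theta\colon L\G\to L\La$ extends to a ucp map $\cB_\G\to\cB_\La$. Either $\theta$ is algebraic, or every such extension is singular.
\end{cor}

\begin{proof}
An extension $\Phi$ exists because $\cB_\La$ is injective. The normal part $\Phi_n$ of $\Phi$ is completely positive and $L\G$-bimodular. So $\Phi_n(1)$ commutes with $L\La$, and it is a scalar $c\ge0$ by Proposition~\ref{prop:comm}(1). If $\Phi$ is not singular, then $c>0$ and $c^{-1}\Phi_n$ is a normal ucp extension of $\theta$. Theorem~\ref{thm:equiv} then applies.
\end{proof}

We can also compute the symmetry group of the inclusion. Let $\Aut(G,\G)$ be the group of automorphisms of $G$ that map $\G$ onto itself.

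\begin{cor}
The group of automorphisms of $\cB_\G$ that preserve $L\G$, modulo those implemented by unitaries of $L\G$, is isomorphic to
\[
\operatorname{Hom}(\G,\bT)\rtimes\big(\Aut(G,\G)/\G\big).
\]
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main} every class is represented by a pair $(\chi,\delta)$. Suppose that this pair is implemented by a unitary $w\in L\G$. The absolute values of the Fourier coefficients of $w$ are constant on the sets $\{\delta(g)hg^{-1}:g\in\G\}$, so one of these sets is finite. Then $\delta=\Ad h$ on a finite index subgroup of $\G$, and hence on $G$ by Borel density. After composing with $\Ad u_h^*$ we may assume that $\delta=\id$. Now $w$ is a scalar because $\G$ is ICC, and so $\chi=1$.
\end{proof}

\begin{example}\label{ex:fuchsian}
Let $G=H=\operatorname{PSL}_2(\bR)$, so that $\Aut(G)$ is the full isometry group of the hyperbolic plane. For torsion-free lattices, Theorem~\ref{thm:main} says that the two inclusions are isomorphic if and only if the two hyperbolic surfaces are isometric. Once-punctured tori thus give a two-parameter family of pairwise non-isomorphic irreducible inclusions of the free group factor $L\mathbb F_2$ in injective factors. In particular, the singular case of Corollary~\ref{cor:dichotomy} does occur in rank one.
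\end{example}

\begin{remark}
Suppose that $G$ and $H$ are simple of real rank at least two. By Mostow--Margulis rigidity, every isomorphism $\G\to\La$ extends to the ambient groups. So the strong form of Connes' conjecture for $\G$ and $\La$ asserts exactly that every isomorphism $L\G\to L\La$ is algebraic. By Theorem~\ref{thm:equiv}, this is equivalent to the assertion that every such isomorphism preserves the Koopman bimodule. We do not know how to characterize this bimodule in terms of $L\G$ alone, and by Example~\ref{ex:fuchsian} a characterization must use higher rank.

Our proof has two further limits. It uses that $\La$ is also a lattice, since Theorem~\ref{thm:limit} is applied on both sides. It also uses that the groups are real: over a non-Archimedean local field the family $\pi_t$ is periodic in $t$, and there is no high frequency limit.
\end{remark}

\end{document}
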